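\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sF}{\mathscr F}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\val}{val}
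\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Special Lagrangians in the four-torus]{Homological mirror symmetry and special Lagrangians in the four-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We refine homological mirror symmetry for the standard 4-torus. For any flat K\"ahler metric, and outside a null set of periods, a Maslov zero Lagrangian surface has Bridgeland stable mirror if and only if it is isomorphic in the Fukaya category to an embedded special Lagrangian. This extends the Abouzaid--Smith classification of genus two surfaces to every genus: after an arbitrarily small perturbation, a Maslov zero surface of genus $g$ is a canonical iterated cone on smooth embedded special Lagrangians whose genera add up to $g$. The perturbation cannot be omitted.
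\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Homological mirror symmetry for the standard four-torus is a theorem of Abouzaid and Smith \cite[Theorem 1.1]{AS}. It followed work of Polishchuk--Zaslow \cite{PZ}, Fukaya \cite{Fukaya} and Kontsevich--Soibelman \cite{KS1}, and Abouzaid's family Floer functor \cite{Ab} has since given a fully faithful mirror embedding for a much larger class of torus fibrations. Such theorems identify a category, but do not say which of its objects are Lagrangian submanifolds. What Abouzaid and Smith call their principal result \cite[Theorem 1.5]{AS} answers that question in genus two: a Maslov zero surface of genus two in $T^4$ is isomorphic to a cone on two linear tori. Sheridan and Smith \cite{SS1,SS2} later studied spheres and tori in $K3$ surfaces in the same spirit. We know of no classification in higher genus.

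The conjectures of Thomas--Yau \cite{TY} and Joyce \cite{Joyce} suggest what it should look like. The mirror equivalence ought to match special Lagrangians with stable objects, and a general Lagrangian ought to be built from special ones. In this paper we prove both statements for the four-torus, in every genus and for every flat metric, once a null set of periods has been excluded.

To state the results, let $\Lambda$ be the Novikov field of series $\sum a_iq^{t_i}$ with $a_i\in\bC$, $t_i\in\bR$ and $t_i\to\infty$. Let $E$ be the Tate curve over $\Lambda$ and $A=E\times E$. Let $X=\bR^4/\bZ^4$, with its standard symplectic form $\omega$. The equivalence of \cite{AS} is
\begin{equation}\label{eq:hms}
D^\pi\sF(X)\simeq D^b(A).
\end{equation}
By a \emph{brane} we mean an object of $\sF(X)$ given by a closed, connected, \emph{embedded} Lagrangian surface of Maslov class zero with a unitary local system of rank one. Fix a prequantum line bundle on $X$. It is flat along a Lagrangian $L$ of genus $g$, and its holonomies around a basis of $H_1(L;\bZ)$ form the vector of \emph{periods} $h\in(\bR/\bZ)^{2g}$. Pushing $L$ along a small closed one-form changes $h$ by the class of that form.

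A flat K\"ahler metric with K\"ahler form $\omega$ has a constant holomorphic two-form $\Omega$. A brane is \emph{special} if $\Omega$ has constant phase along it.

\begin{thm}\label{thm:stable}
Fix any flat K\"ahler metric on $(X,\omega)$. There is a Bridgeland stability condition $\sigma$ on $D^b(A)$ whose central charge corresponds under \eqref{eq:hms} to $\int\Omega$, and there are Lebesgue null sets $\cN_g\subset(\bR/\bZ)^{2g}$, with the following property. A brane of genus $g$ with periods outside $\cN_g$ has $\sigma$-stable mirror if and only if it is isomorphic to a special brane. The surface underlying this special brane is unique.
\end{thm}

The set $\cN_g$ is invariant under change of basis. We call a Lagrangian \emph{generic} if its periods avoid $\cN_g$. Any Lagrangian becomes generic after almost every small deformation by a closed one-form. The classification is then as follows.

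\begin{thm}\label{thm:classify}
Every generic brane $L$ of genus $g$ is an iterated cone on special branes $S_1,\dots,S_l$ of non-increasing phases, such that:
\begin{enumerate}
\item the genera of the $S_i$ add up to $g$;
\item the $S_i$ are mirror to the $\sigma$-stable factors of the mirror of $L$, so they are determined by $L$ up to reordering those of equal phase;
\item two generic branes with the same ordered list $(S_1,\dots,S_l)$ are isomorphic.
\end{enumerate}
\end{thm}

No bound is assumed on the oscillation of the phase of $L$. The $S_i$ are smooth and embedded, and carry no bounding cochains. In low genus, linear tori suffice and no perturbation is needed.

\begin{cor}\label{cor:low}
Every Maslov zero Lagrangian surface $L\subset X$ of genus $g\le3$, equipped with a suitable local system, is an iterated cone on exactly $g$ linear Lagrangian tori with local systems. If $g\le2$, or if $L$ is generic, every local system is suitable.
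\end{cor}

For $g=2$ this is the description as a cone found in \cite{AS}. Their restriction on intersection numbers \cite[Corollary 1.6]{AS} also has an analogue in every genus.

\begin{cor}\label{cor:intersect}
Let $L\subset X$ be a generic Maslov zero Lagrangian surface. There is an embedded special Lagrangian $S$ such that every Hamiltonian image of $L$ transverse to $S$ meets it in at least $\max\{|S\cdot L|+2,\ 2g(S)+1\}$ points.
\end{cor}

The statement one would most like is Theorem \ref{thm:classify} with no hypothesis on the periods. That statement is false.

\begin{prop}\label{prop:sharp}
For every flat K\"ahler metric there is an embedded Maslov zero Lagrangian surface in $X$ on which no brane is an iterated cone on special branes of non-increasing phases.
\end{prop}

The proof of the theorems is a comparison of volumes. Derivations of $\Lambda$ show that the mirror of a brane with sufficiently independent periods is a generic point of its moduli space, and that the same holds for its stable factors. Such a point determines a valuation on the function field of the moduli space. The valuations which can arise in genus $g$ carry a measure of total mass $1/(g-1)!$. Special Lagrangians in a fixed class are holomorphic curves for a rotated complex structure, and their moduli space also has volume $1/(g-1)!$ in period coordinates. Distinct special Lagrangians give distinct valuations, so they account for almost all of them.

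\begin{rem}
We take \eqref{eq:hms} as an input. Our conclusions concern isomorphism in the Fukaya category and not Hamiltonian isotopy, and we do not determine the sets $\cN_g$ explicitly.
\end{rem}

\begin{rem}
Among recent work on the Thomas--Yau--Joyce conjectures in compact manifolds, Stoppa \cite{Stoppa} treats certain Lagrangian spheres in $K3$ surfaces. Kapota and Solomon \cite{KaS} derive a general statement from conjectures which they verify for $T^2$. Decompositions of homology classes on $K3$ surfaces were obtained in \cite{LLS}. The valuations used below are points of the skeleton of Kontsevich and Soibelman \cite{KS2}, although we need none of its theory. The comparison of flux with Mumford's two-form on zero-cycles, and the use of local systems as coordinates on the mirror, appear for tori in \cite{SS2}.
\end{rem}

\section{The Fukaya category}

\subsection{Branes and their mirrors}
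Write $\val$ for the valuation on $\Lambda$ and $U_\Lambda$ for the elements of valuation zero. For a subgroup $G\subset\bR$, let $\Lambda_G$ be the field of series with exponents in $G$.

In full, a brane consists of a surface $L$ as above, a grading, a spin structure, a local system $\xi\in H^1(L;U_\Lambda)$, and a compatible almost complex structure $J_L$ for which $L$ bounds no non-constant holomorphic disc. A generic $J_L$ has this property \cite[Section 3]{AS}. The category $\sF(X)$ is then defined by classical methods \cite{Seidel:book,Seidel:quartic}. We use the following standard properties.
\begin{itemize}
\item Hamiltonian isotopies, which transport all the data, preserve isomorphism classes. Graded symplectomorphisms and local systems on $X$ act by autoequivalences.
\item $HF^*((L,\xi),(L,\xi'))\cong H^*(L;\xi'\xi^{-1})$, as rings when $\xi=\xi'$.
\item For $x\in HF^i(L,L')$ and $y\in HF^{2-i}(L',L)$, the pairing $\int_Lyx=\pm\int_{L'}xy$ is perfect.
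\end{itemize}
An \emph{iterated cone on} $P_1,\dots,P_l$ is an object $\cE$ with a sequence $0=\cE_0\to\dots\to\cE_l=\cE$ whose $i$-th arrow has cone $P_i$.

Let $\cA\subset\sF(X)$ be the full subcategory on the four tori in $T^2\times T^2$ which are products of a chosen meridian or longitude in each factor.

\begin{thm}[Abouzaid--Smith]\label{thm:AS}
The category $\cA$ split-generates $\sF(X)$, and there is an equivalence \eqref{eq:hms}, induced by an $A_\infty$-equivalence, which takes one of the four tori, denoted $F$, to a skyscraper sheaf.
\end{thm}

In \cite{AS} the local systems are trivial. Their proof resolves the diagonal by products of objects of $\cA$, so it applies equally to branes with local systems; compare also \cite{PS}. The mirror of $L$ is $\cY_L\otimes_\cA\cG$, where $\cY_L$ is the Yoneda module of $L$ over $\cA$ and $\cG$ is the mirror of the sum of the four tori. We use the same letter for a brane and its mirror. Translates of $F$ are called \emph{fibres}.

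The lattice $N\subset H_2(X;\bZ)$ on which $\omega$ vanishes is $U^{\oplus2}\oplus\langle-2\rangle$, where $U$ is the hyperbolic plane. Its primitive isotropic vectors are the classes of linear Lagrangian tori. They span $N$, and $Sp_4(\bZ)$ permutes them transitively. Since $\End(E)=\bZ$, the Mukai lattice $\bZ\oplus\NS(A)\oplus\bZ$ has the same rank and discriminant. Both pairings compute minus the Euler form, so \eqref{eq:hms} identifies the two lattices, taking $[L]$ to the Mukai vector of $L$. We call an autoequivalence \emph{linear} if it is induced by a graded lift of an element of $Sp_4(\bZ)$; this includes the shifts.

Tate's uniformisation \cite[Chapter V]{Silverman} gives $A(\Lambda_G)=(\Lambda_G^*/q^\bZ)^2$ whenever $\bZ\subset G$, with coordinates $w_1,w_2$. The form $\eta=d\log w_1\wedge d\log w_2$ is algebraic. We scale the Serre traces $\tr\colon\Ext^2(\cE,\cE)\to\Lambda$ so that the resulting form on $\Ext^1(\cO_x,\cO_x)=T_xA$ is $\eta$.

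\begin{lem}\label{lem:trace}
There is a constant $\lambda\in\Lambda^*$ such that $\tr=\pm\lambda\int_L$ for every brane $L$. Linear autoequivalences preserve the trace of every simple object up to sign.
\end{lem}

\begin{proof}
On each brane the two functionals are proportional. Each takes the same value on $xy$ as on $yx$, up to sign. Their ratios on $L$ and $L'$ therefore agree up to sign when $HF^*(L,L')\ne0$. Every non-zero object has non-zero morphisms to one of the four tori, and these tori are connected by non-zero morphisms. This proves the first claim. A linear autoequivalence consequently preserves $\pm\tr$ on branes, and the same argument extends this to all simple objects.
\end{proof}

\subsection{Periods}
Choose a base point on each Lagrangian and a trivialisation of the prequantum bundle there. Join the ends of each Hamiltonian chord to the base points by paths in the Lagrangians. This assigns an action in $\bR/\bZ$ to every chord, and we lift it to $\bR$.

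We now fix a countable $\bQ$-subspace $G_0\subset\bR$ containing $1$, the periods of the four tori, and the actions of the generators of $\cA$. Put $k=\Lambda_{G_0}$, an algebraically closed field. We enlarge $G_0$ so that $\lambda$, the object $\cG$, the quasi-isomorphism of $\cA$ with the endomorphisms of $\cG$, and the kernels of all linear autoequivalences are defined over $k$. This is possible because they involve only countably many series.

A vector of real numbers is \emph{independent} if its entries are linearly independent over $\bQ$ in $\bR/G_0$. Given a brane $(L,\xi)$, choose a symplectic basis $\gamma_j$ of $H_1(L;\bZ)$ and real lifts $h_j$ of the periods, and put
\[
z_j=q^{h_j}\xi(\gamma_j)\in\Lambda^*.
\]

\begin{lem}\label{lem:series}
After rescaling each generator of $\cY_L$ by a power of $q$, every structure constant of $\cY_L$ is a convergent series $\sum_{\gamma\in H_1(L)}c_\gamma z^\gamma$, with coefficients $c_\gamma\in k$ independent of $\xi$.
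\end{lem}

\begin{proof}
The side of a polygon which lies on $L$, closed up by the chosen paths, has a class $\gamma$. The polygon contributes $\pm q^t\xi(\gamma)$, where $t$ is its topological energy. By Stokes' theorem, $t$ is congruent modulo $\bZ$ to the sum of the periods of the sides and the signed actions of the corners. Rescaling removes the actions of the two corners adjacent to $L$. What remains lies in $h(\gamma)+G_0$.
\end{proof}

\section{Stability conditions on the derived category of sheaves}

The field $\Lambda$ is abstractly isomorphic to $\bC$, so the following results of Bridgeland \cite[Section 15]{Bridgeland} apply to $A$.
\begin{itemize}
\item For $B,H\in\NS(A)_\bR$ with $H$ ample, there is a stability condition $\sigma_{B,H}$ with central charge $Z(b)=\exp(B+iH)\cdot b$. Its heart is the tilt of the category of coherent sheaves at the slope $B\cdot H$. All skyscraper sheaves are stable of phase $1$.
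\item The $\widetilde{GL}{}_2^+(\bR)$-orbits of these form a connected manifold $\Stab$, preserved by all autoequivalences. The planes spanned by the real and imaginary parts of central charges are exactly the positive definite planes in $N_\bR$.
\item The number $e(\cE)=\dim\Ext^1(\cE,\cE)$ is positive for every $\cE\ne0$.
\end{itemize}
For a fixed object, stability is an open condition on $\Stab$ and semistability is a closed one; see \cite[Section 3]{BM}. Put $g(b)=b^2/2+1$. A stable object of class $b$ has $e=2g(b)\ge2$.

The inequality in the next lemma is Mukai's \cite{Mukai:tata}.

\begin{lem}\label{lem:mukai}
Let $P\to\cE\to Q$ be an exact triangle with $\Hom(P,Q)=0$. Then $e(\cE)\ge e(P)+e(Q)$. Given $P$ and $Q$, equality holds for at most one $\cE$ up to isomorphism.
\end{lem}

\begin{proof}
There is a spectral sequence converging to $\Ext^*(\cE,\cE)$ with columns
\[
\Ext^*(P,Q),\qquad\Ext^*(P,P)\oplus\Ext^*(Q,Q),\qquad\Ext^*(Q,P),
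\]
whose differentials point to the right and have degree one. Both $\Ext^0(P,Q)$ and its dual $\Ext^2(Q,P)$ vanish. Hence the degree one part of the middle column survives, as does the cokernel of $\End P\oplus\End Q\to\Ext^1(Q,P)$. If equality holds, this cokernel is zero. The extension class then has an open orbit under $\Aut P\times\Aut Q$, and there is at most one such orbit.
\end{proof}

\begin{lem}\label{lem:filtration}
Fix $\sigma\in\Stab$. Every $\cE\ne0$ is an iterated cone on objects $R_1,\dots,R_l$, where $R_i$ is an iterated extension of $m_i\geq 1$ copies of a stable object $P_i$, the phases are non-increasing, and $\Hom(R_i,\cE/\cE_i)=0$. We have $e(\cE)\ge\sum e(P_i)$. If equality holds, then every $m_i=1$, and the ordered list of the $P_i$ determines $\cE$.
\end{lem}

\begin{proof}
Choose a stable subobject $P_1$ of the first Harder--Narasimhan factor, of the same phase. Let $R_1$ be the largest subobject of that factor whose Jordan--H\"older factors are all isomorphic to $P_1$. Maximality gives $\Hom(P_1,\cE/R_1)=0$. Repeat this with the quotient. By Lemma \ref{lem:mukai}, $e(\cE)\ge\sum e(R_i)$. Moreover
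\[
e(R_i)=m_i^2[P_i]^2+2\dim\End R_i\ge e(P_i).
\]
If $m_i>1$ the inequality is strict, since $R_i\to P_i\to R_i$ is not a scalar. The last assertion follows by applying Lemma \ref{lem:mukai} at each step.
\end{proof}

\begin{lem}\label{lem:isotropic}
An object with $e=2$ is stable for every $\sigma\in\Stab$. A stable object whose class is a multiple of $[F]$ is a shift of a skyscraper sheaf. Hence every stable object of isotropic class is the image of a skyscraper sheaf under a linear autoequivalence.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{lem:filtration}. For the second, shift $\cE$ to the phase of the skyscraper sheaves, and choose $x$ in its support. Then $\Ext^*(\cE,\cO_x)$ is non-zero, lies in degrees $0,1,2$, and has Euler characteristic zero. There is therefore a non-zero map between $\cE$ and $\cO_x$ in one direction, and by stability it is an isomorphism.
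\end{proof}

Let $b^2>0$. Call $\sigma$ \emph{exceptional for $b$} if there is $v\in N$ with $v^2=0$, $v\cdot b=1$ and $Z(v)/Z(b)\in\bR_{>0}$.

\begin{lem}\label{lem:exceptional}
If $\sigma$ is exceptional for $b$, there is no stable object of class $b$.
\end{lem}

\begin{proof}
Suppose $\cE$ is one. After a linear autoequivalence, the objects $\cO_x[-1]$ have class $v$ and the same phase as $\cE$. By stability, $\Ext^*(\cE,\cO_x)$ is then one-dimensional and lies in degree zero for all $x$. So $\cE$ is a line bundle, contradicting $b^2>0$.
\end{proof}

\section{Special Lagrangian surfaces}

\subsection{Phases}
Fix a flat K\"ahler metric and scale $\Omega$ so that $\int_F\Omega=-1$. A grading of $L$ determines a real function $\phi_L$ with $e^{-i\pi\phi_L}\Omega|_L>0$, normalised by $\phi_F=1$. In the conventions of \cite{Joyce}, $\phi_{L[1]}=\phi_L+1$, and a transverse intersection point $p\in CF^*(L,L')$ satisfies
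\begin{equation}\label{eq:index}
0<\deg(p)+\phi_{L'}(p)-\phi_L(p)<2.
\end{equation}
The opposite convention amounts to conjugating $\Omega$.

For each $\phi$, hyperk\"ahler rotation gives a constant complex structure $I_\phi$ with K\"ahler form $\operatorname{Re}(e^{-i\pi\phi}\Omega)$. The real parts of its holomorphic two-forms are spanned by $\omega$ and $\operatorname{Im}(e^{-i\pi\phi}\Omega)$. The special Lagrangians of phase $\phi$ are the smooth $I_\phi$-holomorphic curves. The next argument goes back to \cite{TY}.

\begin{lem}\label{lem:vanish}
Let $S,S'$ be special branes with $\phi_S\ge\phi_{S'}$. If the phases are equal, suppose the surfaces are distinct. Then $HF^i(S,S')=0$ for $i\le0$.
\end{lem}

\begin{proof}
If $\phi_S>\phi_{S'}$, a small Hamiltonian perturbation makes the surfaces transverse and preserves the inequality. If the phases are equal, the surfaces are distinct irreducible curves, so they meet in a finite set. Perturb $S$ by a small Hamiltonian isotopy which is a generic translation near that set. The intersections are then transverse, and the two phases still agree at each of them. In both cases \eqref{eq:index} shows that all generators have positive degree.
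\end{proof}

\begin{lem}\label{lem:ends}
Suppose a brane $L$ is an iterated cone on special branes $S_1,\dots,S_l$ of non-increasing phases. Then the maps $S_1\to L$ and $L\to S_l$ are non-zero. If $L$ is special, its underlying surface is that of $S_1$ or of $S_l$.
\end{lem}

\begin{proof}
For $i<j$ we have $HF^{-1}(S_i,S_j)=0$, so the first claim follows from the long exact sequences. If the second claim failed, Lemma \ref{lem:vanish} would give $\phi_{S_1}<\phi_L<\phi_{S_l}$.
\end{proof}

\begin{lem}\label{lem:sigma}
The function $Z(b)=\int_b\Omega$ is the central charge of some $\sigma=\sigma_{B,H}$. If a special brane $S$ is $\sigma$-stable, its phase for $\sigma$ is $\phi_S$.
\end{lem}

\begin{proof}
The Poincar\'e dual of $\Omega$ lies in $N\otimes\bC$, is isotropic, and pairs to $-1$ with $[F]$. It therefore equals $\exp(B+iH)$, and $\Omega\wedge\bar\Omega>0$ gives $H^2>0$. So $H$ or $-H$ is ample.

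Suppose $-H$ is ample. By Lemma \ref{lem:isotropic}, linear tori are $\sigma_{B,-H}$-stable, with phases $\psi\equiv-\phi\pmod2$. Take linear tori $T,T'$ transverse to $F$ such that $HF^0(T,F)$, $HF^0(T',F)$ and $HF^0(T,T')$ are non-zero. For instance, let $T$ be a section of the fibration and $T'$ the graph over $T$ of the differential of a definite integral quadratic form of the appropriate sign. Then \eqref{eq:index} gives $-1<\phi_T<\phi_{T'}<1$, while stability and Serre duality give $-1\le\psi_T\le\psi_{T'}\le1$. These are incompatible with $\psi\equiv-\phi$. Thus $H$ is ample.

Now let $\psi$ denote the phase for $\sigma$. On stable special branes, $\psi-\phi$ is an even integer. Suppose $S,S'$ are two such, on distinct surfaces, with $HF^i(S,S')\ne0$. Then
\[
0<i+\phi_{S'}-\phi_S<2,\qquad0\le i+\psi_{S'}-\psi_S\le2,
\]
so this integer is the same for $S$ and $S'$. It vanishes for $F$. Given $S$, some linear torus has non-zero intersection number with both $S$ and $F$, because rational points are Zariski dense in the isotropic cone. So it vanishes for $S$.
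\end{proof}

\subsection{The volume of the moduli space}
The count in the next lemma is the simplest of those studied by Bryan and Leung \cite{BrL}. We apply it on both sides of the mirror.

\begin{lem}\label{lem:curves}
Let $C$ be an ample class with $C^2=2g-2$ on an abelian surface in characteristic zero. Suppose no elliptic curve has degree one with respect to $C$. Then the curves of class $C$ form an irreducible variety $\cH$ of dimension $g$, whose general member is smooth and connected. Exactly $g$ of them pass through $g$ general points.
\end{lem}

\begin{proof}
For smoothness see \cite[Chapter 10]{BL}. Let $W$ be the Fourier--Mukai transform of a line bundle of class $C$. It is a vector bundle of rank $g-1$ on the dual surface, with $c_1^2=2g-2$ and $ch_2=1$, and $\cH$ is the bundle of lines in $W$. The curves through a given point form a divisor numerically equivalent to $\zeta=c_1(\cO(1))$. The required number is
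\[
\int_\cH\zeta^g=c_1^2-c_2=\tfrac12c_1^2+ch_2=g.\qedhere
\]
\end{proof}

Let $\cS_b$ be the space of connected embedded special Lagrangians of class $b$. A holomorphic normal field $u$ along $S\in\cS_b$ changes the periods by the class of $\iota_u\omega$, the real part of a holomorphic one-form. The periods are therefore local coordinates on $\cS_b$, and Lebesgue measure in these coordinates is well defined.

\begin{prop}\label{prop:volume}
If there is a $\sigma$-stable object of class $b$, and $g=g(b)$, then $\vol(\cS_b)=1/(g-1)!$.
\end{prop}

\begin{proof}
If $g=1$, we may assume $b=[F]$ by Lemma \ref{lem:isotropic}. The periods identify the space of fibres with $(\bR/\bZ)^2$.

Let $g>1$, and let $\pi\phi$ be the argument of $Z(b)$. Then $b$ is an ample class on $(X,I_\phi)$. An elliptic curve of degree one would make $\sigma$ exceptional, so Lemmas \ref{lem:exceptional} and \ref{lem:curves} apply. Let $p\colon\cC\to\cS_b$ be the universal curve, and let $\varpi$ be the fibre integral along $p$ of the pullback of $\omega^2/2$. As $\omega|_S=0$,
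\[
\varpi(u,u')=\pm\int_S\iota_u\omega\wedge\iota_{u'}\omega.
\]
The intersection form of $S$ is unimodular, so $|\varpi^g|/g!$ is our measure. The map from the $g$-fold fibre product of $\cC$ to $X^g$ is holomorphic of degree $g$. Hence Fubini's theorem gives
\[
\int_{\cS_b}\varpi^g=g\Bigl(\int_X\omega^2/2\Bigr)^g=g.\qedhere
\]
\end{proof}

\section{General objects}

\subsection{The two-form}
Let $\cE\in D^b(A)$ and $\partial\in\Der_k\Lambda$. Base change along $1+\epsilon\partial\colon\Lambda\to\Lambda[\epsilon]$ is a first-order deformation of $\cE$, with a class $\kappa_\cE(\partial)\in\Ext^1(\cE,\cE)$. Put
\[
\tau_\cE(\partial,\partial')=\tr\bigl(\kappa_\cE(\partial)\kappa_\cE(\partial')\bigr).
\]
This is the two-form of Mukai \cite{Mukai:symp} and Mumford \cite{Mumford}. If $\cE$ is spread out over a smooth affine $k$-variety $V$, then $\kappa_\cE$ is a component of the Atiyah class. So $\tau_\cE$ is, up to a universal constant, the component of $ch_2$ in $H^2(\cO_A)\otimes\Omega^2_V$; see \cite[Chapter 10]{HL}. In particular, \emph{$\tau$ is additive in exact triangles}. By our normalisation, $\tau_{\cO_x}=x^*\eta$. By Lemma \ref{lem:trace}, linear autoequivalences preserve $\tau$ on simple objects up to sign.

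Call $\cE$ \emph{general} if $\kappa_\cE$ is surjective. By Serre duality, this says that $\tau_\cE$ has rank $e(\cE)$.

Simple complexes without negative self-Exts are parametrised by an algebraic space $\Spl$, locally of finite type over $k$ \cite{Inaba,Lieblich}. Such an object of $D^b(A)$ amounts to a point of $\Spl$ together with a $k$-embedding of its residue field $K$ in $\Lambda$. We call $K$ its \emph{field of moduli}. The map $\kappa_\cE$ factors through $\Der_k(K,\Lambda)$, and $e(\cE)$ is the dimension of the tangent space to $\Spl$. If $\cE$ is general, it therefore lies over the generic point of a component of dimension $e(\cE)$.

\begin{lem}\label{lem:factors}
Let $\cE$ be general, and take the filtration of Lemma \ref{lem:filtration} for any point of $\Stab$. Then $e(\cE)=\sum e(P_i)$ and all $m_i=1$. The $P_i$ are general and pairwise non-isomorphic. Writing $e(\cE)=2g$ and $e(P_i)=2g_i$, we have
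\begin{equation}\label{eq:product}
\frac{\tau_\cE^g}{g!}=\prod_i\frac{\tau_{P_i}^{g_i}}{g_i!}.
\end{equation}
\end{lem}

\begin{proof}
Since $\tau_\cE=\sum m_i\tau_{P_i}$,
\[
e(\cE)=\operatorname{rank}\tau_\cE\le\sum\operatorname{rank}\tau_{P_i}\le\sum e(P_i)\le e(\cE).
\]
Equality holds throughout, which implies all the assertions.
\end{proof}

\begin{lem}\label{lem:wall}
Let $\cE$ be a simple general object of class $b$, with $b^2>0$. If $\cE$ is strictly semistable for $\sigma'\in\Stab$, then $\sigma'$ is exceptional for $b$.
\end{lem}

\begin{proof}
Let $b_1,\dots,b_l$ be the classes of the stable factors, so $l\ge2$. The identity $g=\sum g_i$ says that $\sum_{i<j}b_i\cdot b_j=l-1$. Form a graph with $b_i\cdot b_j=\dim\Ext^1(P_i,P_j)$ edges between $i$ and $j$. It is connected because $\cE$ is indecomposable, so it is a tree.

The $b_i$ have aligned central charges, so they lie in a subspace of signature $(1,3)$. If two of them had positive square, their product would be at least $2$. A tree has at least two leaves, so some leaf carries an isotropic class $v$. It satisfies $v\cdot b=1$.
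\end{proof}

\subsection{Fields of moduli}
The dichotomy in the next proof belongs to the wall-crossing theory of Minamide, Yanagida and Yoshioka \cite{MYY,YY}. We give the argument because we must keep track of $\tau$.

\begin{prop}\label{prop:fields}
Let $b$ be the class of a general $\sigma$-stable object, and let $g=g(b)$. Up to even shifts, all such objects lie over a single point of $\Spl$. Call its residue field $K_b$. There is a field $\widetilde K_b$, of finite degree $d_1$ over $K_b$ and of finite degree $d_0$ over $k(A^g)$, with
\begin{equation}\label{eq:degrees}
d_1=(g-1)!\,d_0.
\end{equation}
If a $k$-embedding $\widetilde K_b\to\Lambda$ defines the object $\cE$ and the points $x_1,\dots,x_g$, then
\begin{equation}\label{eq:top}
\tau_\cE^g/g!=\pm\,x_1^*\eta\wedge\dots\wedge x_g^*\eta.
\end{equation}
If $g\le3$, then $\cE$ is an iterated cone on $g$ stable objects of isotropic class.
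\end{prop}

\begin{proof}
For $g=1$, Lemma \ref{lem:isotropic} allows us to take $K_b=\widetilde K_b=k(A)$. Assume $g>1$, and consider all general $\sigma$-stable objects $\cE$ of class $b$ and of one fixed phase.

\emph{Case 1: some isotropic $v\in N$ has $v\cdot b=1$.} The class $v'=b-(g-1)v$ is isotropic, and $v\cdot v'=1$. The plane spanned by $v+v'$ and a positive vector orthogonal to $v$ and $v'$ defines an exceptional stability condition. Join $\sigma$ to it by a path $\sigma_t$, and let $t_*$ be the infimum of the exceptional times. By Lemma \ref{lem:wall}, each $\cE$ stays stable for $t<t_*$, and it is semistable at $t_*$. The time $t_*$ is itself exceptional. Otherwise $\cE$ would be stable at $t_*$ and hence nearby, contrary to Lemma \ref{lem:exceptional}. In particular $t_*$ is not the initial time.

After a linear autoequivalence, independent of $\cE$, the objects $\cE$ and $\cO_x[-1]$ have the same phase at $t_*$, and $\chi(\cE,\cO_x)=1$. Thus $\Ext^j(\cE,\cO_x)$ vanishes unless $|j|\le1$. For $j=\pm1$ it vanishes unless $\cO_x[-1]$ is one of the finitely many stable factors of $\cE$. Just before $t_*$ the two phases differ. According to the sign of the difference, the groups with $j=-1$ or those with $j=1$ vanish for all $x$ and all $\cE$.

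In the first case, $\cE$ is locally a two-term complex of vector bundles whose differential is fibrewise injective off a finite set. It is therefore a torsion-free sheaf of rank one. In the second case the same holds for its derived dual. So $\cE$ or $\cE^\vee$ is a line bundle twisted by the ideal of a subscheme of length $g-1$. Being general, $\cE$ lies over the generic point of the irreducible $2g$-dimensional variety $\Hilb^{g-1}(A)\times\Pic^0(A)$.

In particular, $\cE$ is an extension, in one order or the other, of a line bundle $\cL$ and $\bigoplus_{i<g}\cO_{x_i}[-1]$. By Lemma \ref{lem:isotropic}, a fixed linear autoequivalence identifies the line bundles in the class of $\cL$ with the skyscraper sheaves $\cO_{x_g}$. Take $\widetilde K_b=k(A^g)$. Then $d_0=1$, $d_1=(g-1)!$ and $\tau_\cE=\sum\pm x_i^*\eta$.

\emph{Case 2: there is no such $v$.} By Lemma \ref{lem:wall}, $\cE$ is stable at every point of $\Stab$. The lattice $N$ contains a totally isotropic plane, and this plane meets $b^\perp$. After a linear autoequivalence we may therefore assume $b=(0,C,s)$ with $C$ ample. No elliptic curve has degree one with respect to $C$, since it would supply a class $v$.

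After an even shift, $\cE$ lies in the heart of $\sigma_{0,tH}$ for all $t>0$, and its phase tends to $1/2$ as $t\to\infty$. The subobject $H^{-1}(\cE)[1]$, if non-zero, would have phase tending to $1$. So $\cE$ is a sheaf. It is pure of dimension one, because skyscraper sheaves have phase $1$. Let $D\in\cH$ be its Fitting support, and let $k'\subset\Lambda$ be the algebraic closure of the field of definition of $D$ over $k$.

In the Grothendieck group, $\cE$ is a combination of structure sheaves of components of $D$ and of points of $D$. The form $\tau$ of each of these vanishes on $\Der_{k'}\Lambda$, since $\eta$ vanishes on curves. This subspace is thus isotropic for a form of rank $2g$, and so has codimension at least $g$. It follows that $D$ is a generic point of $\cH$, hence smooth. Then $\cE$ is a line bundle on $D$, of a degree $d$ determined by $b$. Being general, it lies over the generic point of the relative Picard variety.

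Choose a point $y$ of the generic curve, defined over an extension of $k(\cH)$ of some finite degree $n$. Let $\widetilde K_b$ be the function field of $D^g$ over that extension. Setting
\[
\cE=\cO_D\bigl(x_1+\dots+x_g+(d-g)y\bigr)
\]
gives $d_1=n\,g!$, and Lemma \ref{lem:curves} gives $d_0=ng$. We have
\[
\tau_\cE=\sum x_i^*\eta+\bigl(\tau_{\cO_D}+(d-g)y^*\eta\bigr).
\]
Let $\mathfrak a$ be the ideal in the algebra of differential forms generated by one-forms from $\cH$. Each $x_i^*\eta$ lies in $\mathfrak a$, the term in brackets lies in $\mathfrak a^2$, and $\mathfrak a^{g+1}=0$. This proves \eqref{eq:top}.

Finally, suppose $b^2\in\{2,4\}$. Then $b$ is primitive. A vector pairing evenly with all of $N$ has square $0$ or $6$ modulo $8$, so $b\cdot N=\bZ$. By Eichler's criterion \cite[Section 3]{GHS}, all such vectors of a given square are related by isometries of $N$. Thus $b$ is equivalent to $(1,g-1)\in U$, and Case 1 applies.
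\end{proof}

\section{Periods and valuations}

\subsection{Derivations of the Novikov field}
A $\bQ$-linear map $\delta\colon\bR/G_0\to\bQ$ defines a continuous $k$-derivation
\[
\partial_\delta\Bigl(\sum a_tq^t\Bigr)=\sum\delta(t)a_tq^t.
\]
These derivations commute. For $w\in\Lambda^*$,
\begin{equation}\label{eq:leading}
\partial_\delta\log w=\delta(\val w)+(\text{terms of positive valuation}).
\end{equation}

\begin{lem}\label{lem:KS}
For a brane $L$ of genus $g$, we have $\kappa_L(\partial_\delta)=\pm\partial_\delta\log z$ in $H^1(L;\Lambda)$. Consequently
\begin{equation}\label{eq:Aside}
\frac{\tau_L^g}{g!}(\partial_{\delta_1},\dots,\partial_{\delta_{2g}})=\pm\lambda^g\det(\partial_{\delta_i}\log z_j).
\end{equation}
If the periods are independent, $L$ is general for every local system. For arbitrary periods, it is general for some local system.
\end{lem}

\begin{proof}
Put $\alpha=\partial_\delta\log z$. The equivalence is defined over $k$, so we may compute $\kappa$ on $\cY_L$. By Lemma \ref{lem:series}, it is the module endomorphism which counts the polygons defining $\cY_L$ with the extra weight $\alpha(\gamma)$. Represent $\alpha$ by a linear combination of curves in $L$. Up to a coboundary coming from the chosen paths, we are counting polygons with one more boundary marked point, constrained to these curves. Stretching off a disc containing the marked point gives a homotopy to the action of the Floer cocycle corresponding to $\alpha$. There are no further degenerations, because $L$ bounds no holomorphic discs. This proves the first claim, and \eqref{eq:Aside} follows from Lemma \ref{lem:trace}.

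If $h$ is independent, choose the $\delta_i$ dual to the $h_j$. The determinant is then non-zero by \eqref{eq:leading}. In general, choose $t_j>0$ independent modulo $G_0+\sum\bQ h_j$, and put $\xi(\gamma_j)=\exp(q^{t_j})$. Choose the $\delta_i$ dual to the $t_j$ and vanishing on the $h_j$. The determinant is $\prod q^{t_j}$.
\end{proof}

\subsection{Valuations}
A point of $A^g(\Lambda)$ has Tate coordinates $w_1,\dots,w_{2g}$. We call $r=(\val w_j)\in(\bR/\bZ)^{2g}$ its \emph{position}. An embedding $\widetilde K_b\to\Lambda$ thus has a position.

Suppose $r$ is independent. A rational function on $A^g$ defined over $k$ is a ratio of everywhere convergent Laurent series in $w$ over $k$. Each non-zero series has a unique term of least valuation at our point. The point is therefore generic, and the valuation $\nu_r$ which it induces on $k(A^g)$ depends only on $r$. Taking $0<r_j<1$, Tate's series show that the two Weierstrass coordinates on the $j$-th copy of $E$ have valuations
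\begin{equation}\label{eq:weierstrass}
\min(r_j,1-r_j)\qquad\text{and}\qquad\min(2r_j,1-r_j).
\end{equation}
These determine $r_j$. They also show that the value group of $\nu_r$ is exactly $G_0+\sum\bZ r_j$.

Now let $L$ be a brane with independent periods and trivial local system. Put $G=G_0+\sum\bZ h_j$, so that $G/G_0\cong H_1(L;\bZ)$. By Lemma \ref{lem:series}, $L$ is defined over $\Lambda_G$, so its field of moduli $K$ lies in $\Lambda_G$. The valuation-preserving $k$-embeddings of $\Lambda_G$ in $\Lambda$ are precisely the maps
\[
\theta_\xi\Bigl(\sum a_tq^t\Bigr)=\sum a_t\,\xi(t)\,q^t,\qquad\xi\in\Hom(G/G_0,U_\Lambda).
\]
Base change along $\theta_\xi$ takes $L$ to $(L,\xi)$.

\begin{lem}\label{lem:dense}
Suppose $G'=\val(K^*)$ has finite index in $G$. Then $K$ is dense in $\Lambda_G$. In particular $G'=G$, and every valuation-preserving $k$-embedding $K\to\Lambda$ defines an object isomorphic to $(L,\xi)$ for some $\xi$.
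\end{lem}

\begin{proof}
Choose $f_j\in K$ whose valuations $t_j$ form a basis of $G'/G_0$. The group $U_\Lambda\cap\Lambda_G$ is divisible, so there is a character $\chi$ of $G/G_0$ with values in it such that $\chi(t_j)=f_jq^{-t_j}$. Let $\chi_0$ be its reduction to $\bC^*$. As $G/G_0$ is finitely generated, $\theta_\chi-\theta_{\chi_0}$ raises valuations by at least a fixed positive amount. Hence $\theta_\chi$ is an automorphism of $\Lambda_G$. It maps $\Lambda_{G'}$ into the closure of $K$.

The extension $\Lambda_G/\Lambda_{G'}$ is finite Galois, and its Galois group preserves the valuation. If $K$ were not dense, some non-trivial valuation-preserving automorphism $\theta_\xi$ would therefore fix $K$. Then $(L,\xi)\cong L$ with $\xi\ne1$. But $HF^0(L,(L,\xi))=H^0(L;\xi)=0$.
\end{proof}

\begin{lem}\label{lem:lambda}
The constant $\lambda$ is $\pm1$.
\end{lem}

\begin{proof}
Take for $L$ a fibre with independent periods. By Lemma \ref{lem:isotropic} it is a shift of $\cO_x$, and $x\in A(\Lambda_G)$. Write $w_j=c_jq^{r_j}\exp(u_j)$, with $c_j\in\bC^*$ and $\val u_j>0$. Choose $\delta_i$ dual to the $h_j$ and put $\partial_i=\partial_{\delta_i}$. Equation \eqref{eq:Aside} reads
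\[
\det\bigl(\delta_i(r_j)+\partial_iu_j\bigr)=\pm\lambda\in k.
\]
Keep only the terms with exponent in $G_0$. This kills the images of $\partial_1$ and $\partial_2$, and so kills
\[
\det(\partial_iu_j)=\partial_1(u_1\partial_2u_2)-\partial_2(u_1\partial_1u_2).
\]
We obtain $\det(\delta_i(r_j))=\pm\lambda\ne0$. Up to sign, the left side is the index in $G$ of $G_0+\bZ r_1+\bZ r_2=\val(K^*)$. By Lemma \ref{lem:dense} this index is one.
\end{proof}

\begin{lem}\label{lem:affine}
Let $L$ be a brane with independent periods $h$ and any local system, and let $P_i$ be its stable factors, of classes $b_i$. Extend the embeddings $K_{b_i}\to\Lambda$ defined by the $P_i$ to the fields $\widetilde K_{b_i}$ in any way. Let $r\in(\bR/\bZ)^{2g}$ be the concatenation of their positions. Then
\[
r=mh+c\quad\text{with}\quad m\in GL_{2g}(\bQ),\quad\det m=\pm1,\quad c\in G_0^{2g}.
\]
\end{lem}

\begin{proof}
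Equations \eqref{eq:product}, \eqref{eq:top} and \eqref{eq:Aside}, with Lemma \ref{lem:lambda}, give
\[
\det(\partial_{\delta_i}\log w_j)=\pm\det(\partial_{\delta_i}\log z_j)
\]
for all choices of the $\delta_i$, with a fixed sign. Taking constant terms and using \eqref{eq:leading}, we find that $r_1\wedge\dots\wedge r_{2g}=\pm h_1\wedge\dots\wedge h_{2g}$ in $\bigwedge^{2g}_\bQ(\bR/G_0)$.
\end{proof}

\subsection{Measurability}
The last lemma of this section is needed only to integrate over $\cS_b$.

\begin{lem}\label{lem:local}
Let $L$ be a brane with independent periods and trivial local system. Let $f_1,\dots,f_n$ be non-zero elements of its field of moduli. Every Lagrangian $L'$ with independent periods which is sufficiently $C^\infty$-close to $L$ can be made into a brane with trivial local system, lying over the same point of $\Spl$, so that the numbers $\val f_j(L')$ are given by fixed affine functions of the periods of $L'$.
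\end{lem}

\begin{proof}
The $\cA$-module structures on the graded space underlying $\cY_L$ form an affine $k$-scheme, whose coordinates are the structure constants. The category $\cA$ is homologically smooth, since $A$ is smooth. Tensoring with $\cG$ therefore gives a family of perfect complexes on $A$, and an open subscheme containing $\cY_L$ maps to $\Spl$. Choose an irreducible open neighbourhood of $L$ in $\Spl$ on which the $f_j$ are regular. We obtain polynomials $p_0,\dots,p_n$ over $k$, in finitely many structure constants and non-zero at $\cY_L$, such that $\{p_0\ne0\}$ maps into this neighbourhood and $f_j=p_j/p_0$ there.

Only polygons with a bounded number of corners enter these polynomials. For those polygons choose $J_{L'}$ and regular perturbation data close to the ones for $L$. Fix a large energy bound which no rigid polygon for $L$ attains. By regularity, Gromov compactness and the absence of discs on $L$, the rigid polygons below this bound for $L$ and for nearby $L'$ correspond bijectively, with the same signs and classes $\gamma$. The exponent of $q$ contributed by a polygon to $c_\gamma$ lies in $G_0$ and varies continuously, so it is constant.

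Thus the series of Lemma \ref{lem:series} for $L$ and $L'$ agree, as series in $z$, up to terms of arbitrarily large valuation. The same then holds for each $p_j$. As $h$ is independent, $p_j$ has a unique term $c_\gamma z^\gamma$ of least valuation for $L$. This term still dominates for nearby $L'$, where its valuation is $\val c_\gamma+h'(\gamma)$.
\end{proof}

\section{Mirror symmetry for stable objects}

We can now show that almost every stable object is a special Lagrangian.

\begin{prop}\label{prop:fill}
Let $b$ be the class of a general $\sigma$-stable object. There is a Borel null set $\cZ_b\subset(\bR/\bZ)^{2g(b)}$ such that every $k$-embedding $\widetilde K_b\to\Lambda$ with position outside $\cZ_b$ defines the mirror of a special brane.
\end{prop}

Given these sets, define $\cN_g$ to consist of the vectors $h$ which are not independent, together with those for which
\[
mh+c\in\cZ_b\times(\bR/\bZ)^{2g-2g(b)}
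\]
for some $m\in GL_{2g}(\bQ)$, $c\in G_0^{2g}$ and $b$ with $g(b)\le g$. This is a countable union of null sets. Define $\cN_g'$ in the same way, using only classes with $g(b)<g$.

\begin{proof}[Proof of Proposition \ref{prop:fill}]
We argue by induction on $g=g(b)$, so that $\cN_g'$ is already defined. Let $\cS'\subset\cS_b$ be the set of surfaces with periods outside $\cN_g'$. It has full measure.

\emph{Step 1: every brane on $S\in\cS'$ is stable.} It is general by Lemma \ref{lem:KS}. If it is not stable, Lemma \ref{lem:factors} shows that its stable factors are general and have $g(b_i)<g$. By Lemma \ref{lem:affine} and the inductive hypothesis they are special branes. Their phases are non-increasing by Lemma \ref{lem:sigma}. As they have smaller genus than $S$, this contradicts Lemma \ref{lem:ends}.

\emph{Step 2: the valuations.} Choose a brane with trivial local system on each $S\in\cS'$; the choice will be specified in Step 4. It defines an embedding $\iota_S\colon K_b\to\Lambda$, and so a valuation $\nu_S$ on $K_b$. There are $d_1$ extensions $\tilde\iota$ of $\iota_S$ to $\widetilde K_b$. By Lemma \ref{lem:affine} their positions are independent, so the value group of $\nu_S$ has rank $2g$ over $G_0$. Lemma \ref{lem:dense} therefore applies. The value group is $G_0+\sum\bZ h_j$, and every embedding inducing $\nu_S$ defines $(S,\xi)$ for some $\xi$. By Lemma \ref{lem:vanish}, special branes on distinct surfaces are not isomorphic. Hence $S\mapsto\nu_S$ is injective.

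\emph{Step 3: an upper bound.} For independent $r$, let $n(r)$ be the number of pairs $(S,\tilde\iota)$ with position $r$. Such a pair induces a valuation $\tilde\nu$ on $\widetilde K_b$ extending $\nu_r$, and $\tilde\nu$ determines $S$. Let $\widetilde G$ be its value group.

All residue fields here are $\bC$, so each local degree equals the corresponding ramification index. The number of extensions of $\iota_S$ which induce $\tilde\nu$ is therefore
\[
\bigl[\widetilde G:G_0+\textstyle\sum\bZ h_j\bigr]=\bigl[\widetilde G:G_0+\textstyle\sum\bZ r_j\bigr].
\]
The equality holds because $\det m=\pm1$ in Lemma \ref{lem:affine}. The right side is the ramification index of $\tilde\nu$ over $\nu_r$, and the sum of these indices over all extensions of $\nu_r$ is $d_0$. So $n(r)\le d_0$, with equality exactly when every extension of $\nu_r$ to $\widetilde K_b$ restricts to some $\nu_S$.

\emph{Step 4: integration.} We first arrange that the multiset of the $d_1$ positions is a Borel function of $S$. By \eqref{eq:weierstrass}, it is determined by the multiset of vectors $\val\tilde\iota(u)\in\bR^{4g}$, where $u$ is the vector of Weierstrass coordinates. A multiset of $d_1$ points in $\bR^{4g}$ is a Borel function of its images under a suitable finite set of integral linear forms, since these images determine its moments of order at most $d_1$. The image under the form $a\in\bZ^{4g}$ is given by the Newton polygon of the characteristic polynomial of the monomial $u^a$ over $K_b$.

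It thus suffices to make $\nu_S(f_j)$ Borel for finitely many $f_j\in K_b^*$. Cover $\cS'$ by countably many of the neighbourhoods of Lemma \ref{lem:local}, and choose the brane on $S$ using the first one which contains it.

Ordering the positions lexicographically now gives $d_1$ Borel maps $\cS'\to(\bR/\bZ)^{2g}$. By Lemma \ref{lem:affine}, each has the form $h\mapsto mh+c$ with $\det m=\pm1$ on the pieces of a countable Borel partition. Proposition \ref{prop:volume} and \eqref{eq:degrees} give
\[
\int_{(\bR/\bZ)^{2g}}n(r)\,dr=d_1\vol(\cS_b)=\frac{d_1}{(g-1)!}=d_0.
\]
Since $n\le d_0$, we have $n(r)=d_0$ outside a Borel null set $\cZ_b$, which we take to contain all dependent vectors. An embedding with position outside $\cZ_b$ induces some $\nu_S$ on $K_b$ by Step 3. By Step 2 it defines a brane $(S,\xi)$.
\end{proof}

\section{Classification of genus $g$ objects}

\subsection{The theorems}

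\begin{proof}[Proof of Theorem \ref{thm:classify}]
The brane $L$ is general by Lemma \ref{lem:KS}. By Lemma \ref{lem:factors} it is an iterated cone on its stable factors $P_i$, which are general and satisfy $\sum e(P_i)=2g$. Lemma \ref{lem:affine}, Proposition \ref{prop:fill} and the definition of $\cN_g$ show that each $P_i$ is a special brane $S_i$. Its genus is $e(P_i)/2$, and the phases are non-increasing by Lemma \ref{lem:sigma}. The last assertion is the case of equality in Lemma \ref{lem:filtration}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The stability condition is that of Lemma \ref{lem:sigma}. If $L$ is stable, then $l=1$ above and $L\cong S_1$. Conversely, suppose $L$ is isomorphic to a special brane, necessarily of genus $g$. By Lemma \ref{lem:ends}, $S_1$ or $S_l$ has genus $g$, so $l=1$. Uniqueness follows from Lemma \ref{lem:vanish}.
\end{proof}

\subsection{Low genus}
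The following is familiar from the case of elliptic curves \cite{PZ}.

\begin{lem}\label{lem:points}
Every stable object of isotropic class is mirror to a linear torus with a local system.
\end{lem}

\begin{proof}
By Lemma \ref{lem:isotropic} it suffices to treat the sheaves $\cO_x$. By Proposition \ref{prop:fill}, those with position outside $\cZ_{[F]}$ are fibres with local systems. The divisible group $X\times H^1(X;U_\Lambda)$ acts by translations and local systems, transitively on such branes. It preserves skyscraper sheaves by Lemma \ref{lem:isotropic}, and so acts by automorphisms of $A$. Since $GL_2(\bZ)$ is residually finite, these automorphisms are translations. The points which come from fibres therefore form a coset of a subgroup of $A(\Lambda)$. Every point is a difference of two points with positions outside $\cZ_{[F]}$, so this coset is all of $A(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:low}]
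By Lemma \ref{lem:KS}, $L$ is general for some local system, and for all of them if its periods are independent. The result then follows from Lemma \ref{lem:factors}, the last statement of Proposition \ref{prop:fields}, and Lemma \ref{lem:points}. If $g=1$, Lemmas \ref{lem:isotropic} and \ref{lem:points} apply directly. If $g=2$, then $[L]^2\ne0$, so the cup product pairing of $L$ is non-degenerate on $H^1(X;\bR)$. Hence $H^1(X;\bR)\to H^1(L;\bR)$ is an isomorphism, and some translate of $L$ has independent periods. Decompose that translate and translate back.
\end{proof}

\subsection{The need for a perturbation}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Take $b=3b_0$ with $b_0\in N$ and $b_0^2=2$, and let $\pi\phi$ be the argument of $Z(b)$. The class $b$ is very ample on $(X,I_\phi)$. A count of Euler characteristics shows that a Lefschetz pencil has $3b^2>0$ nodal members. Let $S_0$ be one. It is irreducible: of two components meeting once, one would be isotropic by the Hodge index theorem, and would have intersection number $1$ with $b=3b_0$.

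The node of $S_0$ has index one. Lagrange surgery in a ball of radius $\epsilon$ therefore gives an embedded graded surface $L_\epsilon$, of genus $10$ \cite{Seidel:graded}. As $\epsilon$ varies, the flux is a multiple of the class dual to the neck, and it is $O(\epsilon^2)$. Cancel it by a closed one-form supported in a fixed annulus around the node, in one branch of $S_0$. The surfaces $L_\epsilon$ are now all Hamiltonian isotopic. They converge to $S_0$ as $\epsilon\to0$, smoothly away from the node. Let $L$ be any brane on one of them, shifted so that its grading corresponds to the phase $\phi$ on $S_0$.

Let $S$ be a special brane. As in the proof of Lemma \ref{lem:vanish}, perturb it to be transverse to $S_0$ and to miss the node. For small $\epsilon$, its intersections with $L_\epsilon$ have the same degrees as its intersections with $S_0$. Hence $HF^0(S,L)=0$ if $\phi_S\ge\phi$, and $HF^0(L,S)=0$ if $\phi_S\le\phi$. If $L$ were an iterated cone on special branes of non-increasing phases, Lemma \ref{lem:ends} would give $\phi_{S_1}<\phi<\phi_{S_l}$, a contradiction.
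\end{proof}

\subsection{Application}

\begin{proof}[Proof of Corollary \ref{cor:intersect}]
Take $S=S_1$ in Theorem \ref{thm:classify}. We have $HF^0(S,L)\ne0$. Since $\Hom(S,L/S)=0$, the group $HF^1(S,S)$ injects into $HF^1(S,L)$. The Floer cohomology of $S$ and $L$ thus has rank at least $2g(S)+1$. It is non-zero in both parities, so its rank also exceeds $|S\cdot L|$ by at least two. This rank bounds from below the number of transverse intersections with any Hamiltonian image of $L$.
\end{proof}

\appendix
\section{Speculation}

In the example of Proposition \ref{prop:sharp}, the period of the neck vanishes. We expect that relations of this kind are the only obstruction, so that Theorems \ref{thm:stable} and \ref{thm:classify} hold whenever $1,h_1,\dots,h_{2g}$ are linearly independent over $\bQ$. We have not proved this. A comparison of volumes cannot detect null sets, and one would need to control the matrices $m$ of Lemma \ref{lem:affine} as a special Lagrangian becomes singular.

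\end{document}
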